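\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}
\title{The maximal first Betti number of a Lefschetz fibration over the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the largest first Betti number of a non-trivial genus $g$ Lefschetz fibration over the sphere is exactly $2g-3$ for every $g\geq 10$. The examples come from a relation in which a product of right hand Dehn twists equals a single commutator. The same relation gives Lefschetz pencils whose first Betti number is within an absolute constant of $2g$.
\end{abstract}

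\section{Introduction}\label{sec:intro}

By theorems of Donaldson and Gompf, closed symplectic $4$-manifolds correspond, up to blow-ups, to Lefschetz fibrations over the sphere. It is therefore natural to ask which restrictions on holomorphic fibrations persist for smooth ones. One such restriction is Xiao's theorem that a non-trivial holomorphic genus $g$ fibration over the sphere has $b_1\leq g+1$ (\cite{X2}).

For $g\geq2$, let $B(g)$ be the maximum of $b_1(X)$ over all non-trivial relatively minimal genus $g$ Lefschetz fibrations $X\to S^2$. Let $B_P(g)\leq B(g)$ be the corresponding maximum for Lefschetz pencils. The fibrations of Matsumoto, Cadavid and Korkmaz have $b_1=g$ when $g$ is even (\cite{Ma,C,K1}). Korkmaz asked whether $b_1\leq g$ always holds (\cite[Problem 2.7]{K2}). Smith's genus $3$ pencil on the $4$-torus has $b_1=4$ (\cite{S2}). Baykur constructed pencils with $b_1=g+1$ for all odd $g\geq 3$ and asked for the value of $B_P(g)$ (\cite{B}). In the other direction, it is known that $B(g)\leq 2g-2$ (see \cite{Li,Kn}). Table~\ref{tbl} compares these bounds, the best that we know of in the literature, with ours.

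\begin{table}[h]
\begin{center}
\begin{tabular}{c||c|c}
$g$ & previously & this paper\\ \hline\hline
$2,3$ & $B=2g-2$ & \\ \hline
$4,\dots,9$ & $2\lceil g/2\rceil\leq B\leq 2g-2$ & $2g-3\leq B\leq 2g-2$\\ \hline
$\geq 10$ & $2\lceil g/2\rceil\leq B\leq 2g-2$ & $B=2g-3$
\end{tabular}
\end{center}
\caption{Bounds for $B=B(g)$}\label{tbl}
\end{table}

\begin{thm}\label{main}
There is an absolute constant $c_0$ such that
\begin{flushleft}
\textup{(1)}\quad $B(g)\geq 2g-3$ \quad for all $g\geq 2$,\\
\textup{(2)}\quad $B_P(g)\geq 2g-c_0$ \quad for all $g\geq2$,\\
\textup{(3)}\quad $B(g)\leq 2g-3$ \quad for all $g\geq 10$.
\end{flushleft}
In particular, $B(g)=2g-3$ for all $g\geq10$, and $B_P(g)/g\to2$ as $g\to\infty$.
\end{thm}

For (1) and (2) we use the method by which Hamada found small Lefschetz fibrations over the torus (\cite{H1}, see also \cite{KO}). One embeds Matsumoto's relation in a larger surface, moves some twists to the side of the boundary twists, and recognizes that side as one commutator. We arrange that all the curves have homology classes in a fixed group of rank $3$. Iterating the commutator shows that a fixed power of a boundary twist has positive factorizations containing arbitrarily high powers of certain other twists. These are then used to cancel the boundary twist itself. The idea of lengthening a factorization by iterating a commutator comes from \cite{BKM,DKP,BMV}. For (3) we derive a numerical identity satisfied by every fibration with $b_1=2g-2$.

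Section~\ref{sec:LF} collects the facts on Lefschetz fibrations that we need, and Section~\ref{sec:rel} prepares the relations. We prove (1) and (2) in Section~\ref{sec:lower}. Section~\ref{sec:upper}, which is independent of the two sections before it, proves (3).

\section{Lefschetz fibrations}\label{sec:LF}

General references are \cite{GS,FM}. We write $\Sigma_g^k$ for the compact oriented surface of genus $g$ with $k$ boundary components, and $\M(\Sigma)$ for the mapping class group of $\Sigma$ relative to its boundary. A simple closed curve and the right hand Dehn twist along it are denoted by the same letter.

Our Lefschetz fibrations $f:X\to S^2$ have fiber $F$ of genus $g\geq2$. They are relatively minimal, have at least one critical point, and have at most one on each fiber. They correspond to relations $c_1\cdots c_n=1$ in $\M(\Sigma_g)$, where $n\geq1$ and the vanishing cycles $c_i$ are essential. A lift of such a relation to a factorization of the boundary twist of $\Sigma_g^1$ gives a Lefschetz pencil with one base point and the same $b_1$. In $\M(\Sigma_g^1)$, a non-empty product of non-trivial right hand twists is never the identity (\cite{S3}).

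Let $K=K_X+2F$ be the relative canonical class. Away from the critical points, $-K$ is the Euler class of the vertical tangent bundle. We have $K\cdot F=2g-2$, and $K\cdot N=2h-1$ for a genus $h$ component $N$ of a reducible fiber. Since $X$ has Euler number $4-4g+n$,
\begin{equation}\label{eq:K2}
K^2=3\sign(X)+2n .
\end{equation}
The meridian of $F$ is torsion in $H_1(X\setminus F)$ because $K\cdot F\neq0$. Hence
\begin{equation}\label{eq:b1}
H_1(X;\Q)=H_1(F;\Q)/\langle [c_1],\dots,[c_n]\rangle .
\end{equation}
The span of the $[c_i]$ is not isotropic. Otherwise the product of the twists would act on homology by $x\mapsto x\pm\sum(x\cdot c_i)[c_i]$, so $\sum(x\cdot c_i)^2=0$ for all $x$. All the $c_i$ would then be separating, which is impossible by a theorem of Smith (\cite{S1}). This recovers $B(g)\leq2g-2$.

\section{Relations on holed surfaces}\label{sec:rel}

Let $\widehat\Sigma$ be the closed surface obtained by capping off $\Sigma$ with disks. For a subgroup $V\subset H_1(\widehat\Sigma;\Z)$, a \emph{$V$-curve} is a simple closed curve in $\Sigma$ whose class lies in $V$. Every separating curve is a $V$-curve.

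We use the lantern relation in the following form. Let $d_1,\dots,d_4$ bound a four-holed sphere, and let $x,x'$ be curves in it with geometric intersection number two. Then $d_1d_2d_3d_4=xx'x''$ for a third curve $x''$ meeting each of them twice. The three curves realize the three ways of dividing the $d_i$ into pairs.

\subsection{Matsumoto's relation}

Write $\Sigma_{2h}^3$ as the union of a pair of pants bounded by $\delta_3,C_1,C_2$ and two copies $R_1,R_2$ of $\Sigma_h^2$, with $\partial R_i=C_i\cup\delta_i$. When $\delta_3$ is capped off, $C_1$ and $C_2$ become one curve $C\subset \Sigma_{2h}^2$. Lifts of the Matsumoto--Cadavid--Korkmaz relation of the following kind are due to Hamada (\cite{H2}). We give a proof from which the properties we need can be read off.

\begin{lem}\label{lem:M}
For $h\geq1$, the element $\delta_1\delta_2\delta_3C_1^{-1}C_2^{-1}\in\M(\Sigma_{2h}^3)$ is a product of $4h+2$ right hand twists along non-separating curves. Hence so is $\delta_1\delta_2C^{-2}\in\M(\Sigma_{2h}^2)$.
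\end{lem}

\begin{proof}
For $\tau\in\C$, let $F_\tau$ be the curve
\[
z^2=u^{2h+1}+1,\qquad u=w^2-\tau^2,
\]
in the $(w,z)$-plane, completed by two points at infinity. It is smooth of genus $2h$ unless $\tau^{4h+2}=1$. In that case it is irreducible, with one Lefschetz critical point at $(0,0)$. There are three disjoint sections: $P_1=(\tau,1)$, $P_2=(-\tau,-1)$, and the point $P_3$ at infinity where $z/w^{2h+1}=1$. We remove neighborhoods of them, trivialized by $\zeta_1=w-\tau$, $\zeta_2=w+\tau$ and $\zeta_3=1/w$. The monodromy along a large circle $|\tau|=r$ is then a product of $4h+2$ right hand twists along non-separating curves.

We now compute this monodromy directly. Recall that gluing two fixed surfaces by $z_1z_2=t$, where $z_1,z_2$ are coordinates centered in the deleted disks, produces a right hand twist when $t$ winds once positively.

The part $|u|\leq2$ of $F_\tau$ has two components, near $w=\tau$ and $w=-\tau$. They give $R_1$ and $R_2$, and each is trivialized over the circle by $(u,z)$. On the part $|u|\geq2$ put
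\[
\xi=zu^{-h}(1+u^{-2h-1})^{-1/2},\qquad \xi'=\xi/\tau,\qquad w'=w/\tau .
\]
Then $\xi^2=u$ and $\xi'^2=w'^2-1$, so this part is trivialized by $(w',\xi')$. The gluing along $C_i$ is $\xi^{-1}\xi'=\tau^{-1}$, which contributes $C_i^{-1}$. The gluings at the three sections are
\[
u\zeta_1^{-1}\approx2\tau,\qquad u\zeta_2^{-1}\approx-2\tau,\qquad w'^{-1}\zeta_3^{-1}=\tau ,
\]
which contribute $\delta_1$, $\delta_2$ and $\delta_3$.
\end{proof}

\begin{lem}\label{lem:M2}
Let $h=1$. For $i=1,2$, let $T_i\subset R_i$ be a one-holed torus, and let $a_i,a_i'$ be a basis of $H_1(T_i)$ with $a_i\cdot a_i'=1$.\\
\textup{(1)} The six curves in Lemma~\ref{lem:M} can be chosen so that their classes in $H_1(\Sigma_2^2)$ lie in $\langle a_1+a_2,\ a_1'+a_2'\rangle$.\\
\textup{(2)} Let $Z\subset\Sigma_2^2$ be the union of $T_1$, $T_2$ and a band crossing $C$ once. In the factorization of $\delta_1\delta_2C^{-2}$ we may require, in addition, that one of the curves lies in $Z$.
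\end{lem}

\begin{proof}
The complement of $T_i$ in $R_i$ is a pair of pants. So any two choices of the data are related by an orientation-preserving diffeomorphism, and it suffices to treat one choice in the fiber $F_r$ above.

The fiberwise involution $\iota(w,z)=(-w,-z)$ exchanges $P_1$ with $P_2$ and $R_1$ with $R_2$. It preserves the real arc
\[
\gamma=\{w\geq r,\ z\geq1\}\cup\{P_3\}\cup\{w\leq-r,\ z\leq-1\},
\]
which joins $P_1$ to $P_2$ and crosses each $C_i$ once. Let $Z$ be the complement of an invariant neighborhood of $\gamma$, and let $T_i$ be $Z\cap R_i$, slightly shrunk. Choose the bases so that $a_2=\iota_*a_1$ and $a_2'=\iota_*a_1'$. We have
\[
H_1(\Sigma_2^2)=H_1(T_1)\oplus H_1(T_2)\oplus\Z[\delta_1],\qquad \iota_*[\delta_1]=-[\delta_1].
\]
Thus the $\iota$-invariant classes form the group $\langle a_1+a_2,a_1'+a_2'\rangle$. Near a critical point, the vanishing cycle is a circle on which $\iota$ acts freely, hence preserving the orientation. Its class is therefore invariant, which proves (1).

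Take $[1,r]$ as one of the vanishing paths. Its vanishing cycle lies over the real segment $|w|\leq\sqrt{r^2-1}$, so it misses $\gamma$. This proves (2).
\end{proof}

\subsection{Relations in higher genus}

From now on $Z\cong\Sigma_2^1$ is a fixed union of one-holed tori $T_1,T_2$ and a band. We fix bases as above and put
\[
e=\partial Z,\qquad V_0=\langle a_1+a_2,\ a_1'+a_2'\rangle\subset H_1(Z).
\]
Let $S\cong\Sigma_3^1$ be the union of $Z$, a one-holed torus $T$ with boundary $s$, and a pair of pants $P$ bounded by $e$, $s$ and $\delta=\partial S$. Part (1) of the next lemma is Baykur's construction of genus $3$ pencils (\cite{B}).

\begin{lem}\label{lem:three}
The following hold in $\M(S)$.\\
\textup{(1)} $\delta$ is a product of $12$ right hand twists along non-separating $V_0$-curves.\\
\textup{(2)} $\delta es^{-1}$ is a product of $24$ right hand twists along non-separating $V_0$-curves. One of these curves, say $\beta$, lies in $Z$.
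\end{lem}

\begin{proof}
Let $s_i=\partial T_i$, and let $c$ be the core arc of the band. In the four-holed sphere bounded by $\delta,s_1,s_2,s$, take a lantern relation $\delta s_1s_2s=ee_1e_2$. Here $e_i$ bounds a neighborhood of $\delta\cup c_i\cup s_i$, for an arc $c_i$ disjoint from $c$. The relation gives
\begin{equation}\label{eq:split}
\delta es^{-1}=(\delta s_2e_2^{-1})(\delta s_1e_1^{-1}).
\end{equation}

Fix $\{i,j\}=\{1,2\}$. In the three-holed torus $S\setminus(T_1\cup T_2)$, the arcs $c_i$ and $c$ join the holes $\delta,s_i,s_j$ in a chain. So we can choose disjoint non-separating curves $\nu,\mu,\mu'$ such that $\nu$ crosses $c_i$ once, $\mu$ crosses $c$ once, and there are no other crossings with these two arcs. They cut the three-holed torus into pairs of pants bounded by
\[
(\mu',\delta,\nu),\qquad(\nu,s_i,\mu),\qquad(\mu,s_j,\mu').
\]
The union of the first two carries a lantern relation $\mu\mu'\delta s_i=e_i\nu\nu'$, where $\nu',s_i,\mu'$ bound a pair of pants. Hence
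\[
\delta s_ie_i^{-1}=\nu\nu'\mu^{-1}\mu'^{-1}=(\nu\mu'\mu^{-2})(\nu'\mu\mu'^{-2}).
\]
Each factor on the right is the element $\delta_1\delta_2C^{-2}$ of an embedded $\Sigma_2^2$ which has $T_1$ and $T_2$ on opposite sides of $C$. The first of these subsurfaces contains $Z$, and the band crosses $\mu$ once. So Lemma~\ref{lem:M2} and \eqref{eq:split} prove (2).

For (1), write $\delta=(\nu\mu'\mu^{-2})(\mu^2\delta\nu^{-1}\mu'^{-1})$. The second factor is the element $\delta_1\delta_2\delta_3C_1^{-1}C_2^{-1}$ of the surface obtained by cutting $S$ along $\mu$. Lemma~\ref{lem:M2}~(1) applies to both factors.
\end{proof}

\begin{lem}\label{lem:high}
Let $h\geq1$. Write $\Sigma_{h+2}^1$ as the union of $Z$, a copy of $\Sigma_h^1$ with boundary $\sigma$, and a pair of pants bounded by $e$, $\sigma$ and $\rho=\partial\Sigma_{h+2}^1$. Then $\rho\, e^{2h-1}\sigma^{-1}$ is a product of right hand twists along $V_0$-curves.
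\end{lem}

\begin{proof}
The case $h=1$ is Lemma~\ref{lem:three}~(2). For $h>1$, choose curves $\sigma',\sigma''$ in $\Sigma_h^1$ which bound a pair of pants with $\sigma$ and cut off positive genera $h',h''$. Take a lantern relation $\rho e\sigma'\sigma''=\sigma\rho'\rho''$, where $\rho'$ encloses $e,\sigma'$ and $\rho''$ encloses $e,\sigma''$. Then
\[
\rho\, e^{2h-1}\sigma^{-1}=(\rho'e^{2h'-1}\sigma'^{-1})(\rho''e^{2h''-1}\sigma''^{-1}),
\]
and we conclude by induction.
\end{proof}

\section{Proof of the lower bounds}\label{sec:lower}

Given $V\subset H_1(\widehat\Sigma;\Z)$, let $\M_V\subset\M(\Sigma)$ be the subgroup preserving $V$. For $\phi,\psi\in\M_V$ we write
\[
\phi\succeq\psi
\]
if $\phi\psi^{-1}$ is a possibly empty product of right hand twists along $V$-curves. Such products form a conjugation invariant submonoid of $\M_V$. Hence $\succeq$ is transitive, and inequalities may be multiplied together and conjugated by elements of $\M_V$. They remain true when $V$ is enlarged. They also remain true in a larger surface $\Sigma'$, provided that each component of $\partial\Sigma$ is null-homologous in $\widehat{\Sigma'}$.

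Fix a non-separating curve $y\subset T$ and put
\[
V=V_0\oplus\Z[y]\subset H_1(\widehat S;\Z).
\]
This group has rank $3$. Let $S'\cong\Sigma_3^2$ be the union of $S$ and a pair of pants bounded by $\delta$ and two new curves $x,\sigma$. We say that a curve in $S$ or $S'$ has \emph{type I} if its class is $v+k[y]$, with $v\in V_0$ primitive and $k\in\Z$. It has \emph{type II} if its class is $\pm[y]$.

On either surface, $\M_V$ acts transitively on the curves of each type. Indeed, the mapping class group surjects onto $Sp(6,\Z)$, and the kernel is transitive on the curves in a given primitive class. So it is enough to move the classes of type I to one another by symplectic maps preserving $V$. The diagonal action of $SL(2,\Z)$ on $H_1(T_1)\oplus H_1(T_2)$ is transitive on the primitive elements of $V_0$. The map $v\mapsto v+(v\cdot a_1')[y]+(v\cdot y)a_1'$ fixes $[y]$ and adds $[y]$ to $a_1+a_2$. These maps suffice.

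\begin{lem}\label{lem:power}
Let $m\geq1$ be arbitrary.\\
\textup{(1)} In $S$ we have $\delta^8\succeq c^m$ if $c$ has type I, and $\delta^{24}\succeq c^m$ if $c$ has type II.\\
\textup{(2)} In $S'$ we have $(x\sigma)^{408}\succeq c^m$ if $c$ has either type.
\end{lem}

\begin{proof}
Boundary twists are central, so each inequality needs to be proved for only one curve of the given type.

(1) Lemma~\ref{lem:three}~(1) gives $\delta\succeq c$ for every $c$ of type I. Let $v\in V_0$ be primitive. The classes $v$ and $v+[y]$ span a primitive isotropic subgroup. They are therefore represented by disjoint curves $c,c'$ that cut a subsurface $\Sigma_2^1\subset S$ into a five-holed sphere. In it choose a curve $c''$ bounding a pair of pants with $\partial\Sigma_2^1$ and one side of $c$. What remains is a four-holed sphere bounded by $c,c'',c',c'$, which all have type I. Its lantern curves have classes $0$, $\pm(2v+[y])$ and $\pm[y]$. Thus
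\begin{equation}\label{eq:typeII}
c\,c''c'^2\succeq y'\qquad\text{for some curve $y'$ of type II.}
\end{equation}
It follows that $\delta^4\succeq y'$ for every $y'$ of type II.

Next we write $\delta es^{-1}$ as a commutator. Cutting the two-holed torus $P\cup T$ along $y$ gives a lantern relation $\delta ey^2=sy_1y_2$, where $y_1,y_2$ have type II. Each of the pairs $(y,y_2)$ and $(y_1,y)$ cuts $P\cup T$ into two pairs of pants, one containing $\delta$ and the other containing $e$. So there is $\phi\in\M(P\cup T)$ with $\phi(y)=y_1$ and $\phi(y_2)=y$. With $\psi=y_2y^{-1}$, Lemma~\ref{lem:three}~(2) becomes
\[
\phi\psi^{-1}\phi^{-1}\psi=(y_1y^{-1})(y_2y^{-1})=\delta es^{-1}\succeq\beta .
\]
The map $\phi$ is the identity on $Z$ and sends $[y]$ to $\pm[y]$. Hence it lies in $\M_V$ and commutes with $\beta$. We conjugate the last inequality by $\phi^{m-1},\dots,\phi,1$ and multiply the results in this order. The left side telescopes, and we obtain
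\[
\beta^m\preceq\phi^m\psi^{-1}\phi^{-m}\psi\preceq(\phi^my\phi^{-m})\,y_2\preceq\delta^8 .
\]
This settles type I. For type II, \eqref{eq:typeII} gives $y'^m\preceq c^mc''^mc'^{2m}\preceq\delta^{24}$.

(2) Choose curves $c_1,c_2\subset S$ of type I which bound a pair of pants with $\delta$. The lantern relation on the four-holed sphere bounded by $x,\sigma,c_1,c_2$ gives $\delta\preceq x\sigma c_1c_2$. By (1),
\[
\delta^{17}\preceq(x\sigma)^{17}c_1^{17}c_2^{17}\preceq(x\sigma)^{17}\delta^{16}.
\]
So $\delta\preceq(x\sigma)^{17}$, and (2) follows from (1) because $17\cdot24=408$.
\end{proof}

We can now cancel the boundary twist $\sigma$.

\begin{lem}\label{lem:cancel}
Let $h\geq1$, and let $\Sigma_{h+3}^1$ be obtained by gluing $\Sigma_h^1$ to $S'$ along $\sigma$. Put $L=2^{12}$. Then $x^L\succeq\sigma^m$ for every $m\geq1$.
\end{lem}

\begin{proof}
Choose a curve $\rho\subset S'\setminus(Z\cup T)$ which bounds a pair of pants with $e$ and $\sigma$. Let $c$ be either $e$ or $\rho$. Then $c$ separates $\beta$ from $y$ in $S'$. Join $c$ to $\beta$ by an arc on one side, and to $y$ by an arc on the other. Thickening gives a four-holed sphere around $c$, bounded by $\beta$, $y$, a curve $\beta'$ homologous to $\beta$, and a curve $y'$ homologous to $y$. Its lantern curves are $V$-curves, so $c\preceq\beta\beta'yy'$. By Lemma~\ref{lem:power}~(2), every positive power of $c$ is $\preceq(x\sigma)^{4\cdot408}$.

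Lemma~\ref{lem:high} says that $\sigma\preceq\rho\, e^{2h-1}$. Since $\rho$ and $e$ commute, for every $k\geq1$ we get
\[
\sigma^k\preceq\rho^ke^{(2h-1)k}\preceq(x\sigma)^{8\cdot408}\preceq x^L\sigma^L .
\]
Take $k=L+m$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{main} (1)}]
For $g=2,3$, the relations of Lemmas~\ref{lem:M2} and~\ref{lem:three}~(1) give $b_1=2g-2$. Let $g=h+3\geq4$. By Lemma~\ref{lem:cancel}, $x^L$ is a product of right hand twists along $V$-curves, one of which is $\sigma$. Cap off $x$ and discard the curves that become null-homotopic. The curve $\sigma$ remains essential, so we obtain a non-trivial genus $g$ Lefschetz fibration. Its vanishing cycles have classes in $V$, and \eqref{eq:b1} gives $b_1\geq2g-3$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{main} (2)}]
Put $x_0=x$. For $i=1,\dots,12$, attach along $x_{i-1}$ a surface of genus $3\cdot2^{i-1}$ with boundary $x_{i-1}\cup x_i$. Then $x_i$ and $\sigma$ bound a surface of genus $3\cdot2^i$, which $x_{i-1}$ divides into halves of equal genus. Altogether we get $\Sigma_g^1$ with $g=3L+h$ and boundary $x_{12}$.

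Enlarge $V$ to the group of rank $6L$ carried by the subsurface between $x_{12}$ and $\sigma$. Lemma~\ref{lem:M} gives $x_i\sigma\succeq x_{i-1}^2$. By induction, $x_{12}\sigma^{2^i-1}\succeq x_{12-i}^{2^i}$. Together with Lemma~\ref{lem:cancel} this yields
\[
x_{12}\sigma^{L-1}\succeq x^L\succeq\sigma^L,\qquad\text{that is,}\qquad x_{12}\succeq\sigma .
\]
So the boundary twist is a product of non-trivial right hand twists along $V$-curves, one of which is $\sigma$. None of these curves is boundary parallel, since otherwise the product of the remaining twists would be the identity. We thus obtain a genus $g$ pencil with $b_1\geq2g-6L$ for every $g>3L$. For $g\leq3L$ this bound is trivial, so we may take $c_0=6L$.
\end{proof}

\section{Proof of the upper bound}\label{sec:upper}

Let $f:X\to S^2$ have $b_1(X)=2g-2$, with $n_0$ irreducible and $n_1$ reducible singular fibers. Cohomology has rational coefficients throughout. In this section $V\subset H_1(F;\Z)$ denotes the smallest primitive subgroup containing the vanishing cycles. By Section~\ref{sec:LF}, $n_0>0$ and $V$ has a basis of two elements with intersection number $d\geq1$.

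We attach an elliptic fibration to $f$, as Xiao did for holomorphic genus $2$ fibrations (\cite{X1}). The orthogonal projection onto $V\otimes\Q$ maps $H_1(F;\Z)$ onto the dual lattice $\Lambda=\frac1dV$. A non-separating vanishing cycle has class $d\lambda$ with $\lambda\in\Lambda$ primitive. Its twist acts on the torus $J=(V\otimes\mathbb{R})/\Lambda$ as the $d$-th power of a right hand twist. Separating twists act trivially. Hence the associated $J$-bundle extends to an elliptic fibration $E\to S^2$ with $n_0$ fibers of type $I_d$ and a zero section $O$. Its Euler number is $dn_0$, so
\[
\sign(E)=-\tfrac23dn_0,\qquad b_2^-(E)=\tfrac56dn_0-1,\qquad O^2=-\tfrac1{12}dn_0 .
\]

\begin{lem}\label{lem:d}
We have $d\leq5$ and $K^2=(d-1)n_0-n_1$.
\end{lem}

\begin{proof}
The fiber components of $E$ disjoint from $O$ span a negative definite subspace of dimension $(d-1)n_0$. So $d-1<\frac56d$, which gives $d\leq5$.

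By Meyer's theorem (\cite{Me}), the signature of a surface bundle over a compact surface depends only on the real symplectic local system formed by the first homology of the fibers. It is additive in the local system and vanishes on trivial ones. Therefore $X$ and $E$ have the same signature once neighborhoods of the singular fibers are removed. Such a neighborhood has signature $0$ for an irreducible fiber of $X$, $-1$ for a reducible one, and $1-d$ for a fiber of type $I_d$. Thus $\sign(X)=-\frac23dn_0+(d-1)n_0-n_1$. Now apply \eqref{eq:K2}.
\end{proof}

We will compute $K^2$ in a second way. Let $\overline E$ be obtained from $E$ by collapsing the chains of fiber components disjoint from $O$, and put
\[
\Theta=\tfrac1d[O]+\tfrac{n_0}{24}F\in H^2(\overline E).
\]
Here and below $F$ also denotes the class of a fiber of any space over $S^2$. Note that $\Theta^2=0$ and $\Theta(O)=-n_0/24$.

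Let $Y$ be the set $\{(p,q)\in X\times X: f(p)=f(q)\}$, with the point $(p,p)$ removed for each critical point $p$. It is a smooth oriented $6$-manifold. Let $\Delta\in H^2(Y)$ be the class of the diagonal. For $a\in H^*(X)$, we write $a_1,a_2$ for its pull-backs by the two projections.

The group $H^1(X)$ is the annihilator of $V$ in $H^1(F)$. Choose a symplectic basis $u^{(i)},v^{(i)}$ $(0\leq i\leq g-1)$ of $H^1(F)$ whose elements with $i\geq1$ span $H^1(X)$. Define
\[
\alpha=\sum_{i\geq1}u^{(i)}v^{(i)},\qquad \eta=\tfrac12K-\alpha,\qquad
\omega=-\sum_{i\geq1}\bigl(u^{(i)}_1v^{(i)}_2+u^{(i)}_2v^{(i)}_1\bigr).
\]
Then $\alpha\cdot F=g-1$ and $\eta\cdot F=0$, and $\omega$ restricts to $-2\alpha$ on the diagonal.

Consider a reducible fiber $N\cup N'$ whose components have genera $h,h'\geq1$. We have $H^1(F)=H^1(N)\oplus H^1(N')$. Let $t$ and $t'$ be the values of $u^{(0)}v^{(0)}$ on $N$ and $N'$. Then
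\[
t+t'=1,\qquad \alpha(N)=h-t,\qquad \alpha(N')=h'-t',\qquad \eta(N)=-\eta(N')=\varepsilon,
\]
where $\varepsilon=t-\frac12$. From now on $\sum$ without an index runs over the reducible fibers. In $H^2(Y)$ put
\[
D=\Delta+\eta_1+\eta_2-\omega,\qquad G=-\tfrac12\sum\bigl([N\times N']+[N'\times N]\bigr).
\]
The next lemma adapts the known formula for the pull-back of the theta class by the difference map (see \cite{HR}).

\begin{lem}\label{lem:theta}
There is a continuous map $\Phi:Y\to\overline E$ with $\Phi^*\Theta=D+G-\frac{n_0}{24}F$. Consequently
\begin{equation}\label{eq:square}
(D+G)^2=\tfrac{n_0}{12}\,DF\qquad\text{in }H^4(Y).
\end{equation}
\end{lem}

\begin{proof}
On each regular fiber we take a map $j:F\to J$ inducing the projection $H_1(F;\Z)\to\Lambda$, and we put $\Phi(p,q)=j(p)-j(q)$. Up to translation, $j$ is the same thing as a closed $V\otimes\mathbb R$-valued $1$-form in a fixed cohomology class. Local choices can therefore be patched by a partition of unity on the base, and it suffices to choose $j$ near the singular fibers. A neighborhood of a reducible fiber has the same $H_1$ as $F$, so $j$ can be defined on all of it.

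Near an irreducible singular fiber, write $f=z_1z_2=b$ around the critical point. Let $c$ be the vanishing cycle, with $[c]=d\lambda$. We model $\overline E$ by the Tate curve with fibers $\C^*/b^{d\Z}$, whose central fiber is nodal. Around the critical point put $j=z_1^d$, which equals $z_2^{-d}$ modulo $b^d$. The rest of the neighborhood of the fiber is the product of a disk and the surface $F$ cut along $c$. The projection maps the homology of this surface onto $\Z\lambda$, and sends its two boundary circles to $\pm d\lambda$. So $j$ extends over it as a map to $\C^*$ inducing this homomorphism. On a regular fiber, $j_*$ is then onto and has the same kernel as the projection. This identifies $\C^*/b^{d\Z}$ with $J$. The map $j$ is continuous and sends only the critical point to the node. The complement of the node is a family of groups acting continuously on the Tate curve, and inversion extends over the node. Hence $j(p)-j(q)$ is defined and continuous unless both $p$ and $q$ are critical. This constructs $\Phi$.

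Put $R=\Phi^*\Theta-D-G$. It is invariant under exchanging the two factors. On the diagonal, $\Phi$ maps to $O$, the class $D$ restricts to $-K+2\eta+2\alpha=0$, and $G$ restricts to $0$. So $R$ restricts there to $-\frac{n_0}{24}F$. It remains to show that $R$ is a multiple of $F$.

On $F\times F$, the class $\Phi^*\Theta$ is the term $i=0$ of
\[
\sum_{i\geq0}\bigl(u^{(i)}_1-u^{(i)}_2\bigr)\bigl(v^{(i)}_1-v^{(i)}_2\bigr)=\Delta+\tfrac12(K_1+K_2),
\]
and the other terms add up to $\alpha_1+\alpha_2+\omega$. So $R$ vanishes on $F\times F$. Over the set $U$ of regular values, $R$ therefore lies in $H^1(U;H^1(F)\oplus H^1(F))$. By symmetry it equals $a_1+a_2$ for some $a\in H^2(f^{-1}(U))$, and restricting to the diagonal gives $2a=0$. Thus $R$ is a linear combination of the components of the singular fibers of $Y\to S^2$.

An irreducible fiber of $f$ contributes a multiple of $F$. A reducible one contributes four components. Let $q$ be a smooth point of this fiber, lying on the component $N''\in\{N,N'\}$. The value of a combination of the four components on $N\times\{q\}$ is the coefficient of $N'\times N''$ minus that of $N\times N''$. On this cycle, $(\Phi^*\Theta,D,G)$ takes the values
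\[
(t,\ t+\tfrac12,\ -\tfrac12)\quad\text{if }q\in N,\qquad\quad (t,\ t-\tfrac12,\ \tfrac12)\quad\text{if }q\in N'.
\]
So $R$ vanishes on $N\times\{q\}$, and by symmetry on $\{q\}\times N$. The four coefficients of $R$ are therefore equal, and $R$ is a multiple of $F$.

Finally, \eqref{eq:square} follows from $\Theta^2=0$ and $F^2=GF=0$.
\end{proof}

\begin{lem}\label{lem:second}
We have $K^2=\frac12(g-1)n_0-n_1+6\sum(ht'^2+h't^2-tt')$.
\end{lem}

\begin{proof}
A class in $H^2(X\times X)$ can be represented by a form vanishing near the removed points. This form has compact support on $Y$, so we may multiply \eqref{eq:square} by it and integrate. We use the following facts.
\begin{itemize}
\item[(a)] The closure of $Y$ in $X\times X$ is dual to $F_1+F_2$.
\item[(b)] Since $\Delta^2=-\Delta K_1$, we have $D^2=\Delta K_1+(\eta_1+\eta_2-\omega)^2$.
\item[(c)] In $Y$, the diagonal, $N\times N'$ and $N'\times N$ are pairwise disjoint. The four components of a fiber add up to $F$. Hence $[N\times N']^2=-[N\times p]-[p\times N']$, where $p$ is the node.
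\item[(d)] Expanding the square gives $\omega^2(A\times F)=-2\alpha(A)$ for $A\in H_2(X)$.
\item[(e)] We have $\omega^2(N\times N')=-2tt'$. Indeed, the sum defining $\omega$, extended to all $i\geq0$, does not depend on the symplectic basis. Computing it in a basis adapted to $H^1(N)\oplus H^1(N')$ shows that it vanishes on $N\times N'$. So $\omega=u^{(0)}_1v^{(0)}_2+u^{(0)}_2v^{(0)}_1$ there.
\end{itemize}
For $a\in H^2(X)$, these facts give the following integrals of products over $Y$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cc}
 & a_1 & \omega\\ \hline
D^2 & 2\,\eta\cdot a+\eta^2\,(a\cdot F) & 4\,\eta\cdot\alpha-4\alpha^2\\
2DG & \sum\varepsilon\,\bigl(a(N)-a(N')\bigr) & -4\sum tt'\\
G^2 & -\frac14n_1\,(a\cdot F) & 0\\
DF & a\cdot F & 0
\end{array}
\]
By \eqref{eq:square}, the first column with $a=\eta$ and the second column give
\[
\eta^2=-\sum\varepsilon^2,\qquad \alpha^2=\eta\cdot\alpha-\sum tt' .
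\]
Since $\varepsilon^2+tt'=\frac14$, it follows that
\[
K^2=4(\eta+\alpha)^2=12\,\eta\cdot\alpha-n_1 .
\]
Now use the first column with $a=\alpha$. As $\alpha\cdot F=g-1=\alpha(N)+\alpha(N')$, we get
\begin{align*}
2\,\eta\cdot\alpha
&=\tfrac1{12}(g-1)n_0+\sum\Bigl(\alpha(N)\bigl(\varepsilon-\tfrac12\bigr)^2+\alpha(N')\bigl(\varepsilon+\tfrac12\bigr)^2\Bigr)\\
&=\tfrac1{12}(g-1)n_0+\sum\bigl(ht'^2+h't^2-tt'\bigr).
\end{align*}
Substituting this into the formula for $K^2$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{main} (3)}]
We know that $b_1(X)\leq2g-2$. If equality holds, Lemmas~\ref{lem:d} and~\ref{lem:second} give
\begin{equation}\label{eq:identity}
(2d-g-1)\,n_0=12\sum\bigl(ht'^2+h't^2-tt'\bigr).
\end{equation}
Since $h,h'\geq1$, each summand is at least $t^2-tt'+t'^2>0$. As $n_0>0$ and $d\leq5$, we conclude that $g\leq2d-1\leq9$.
\end{proof}

\begin{remark}
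(1) Identity \eqref{eq:identity} can be tested on known fibrations. Matsumoto's has $g=d=2$, $n_0=6$, and two reducible fibers with $t=\frac12$, so both sides equal $6$. The fibration of Lemma~\ref{lem:three}~(1) has $g=3$, $d=2$ and $n_1=0$, so both sides vanish.\\
(2) For $4\leq g\leq9$ we have not decided whether $B(g)$ is $2g-3$ or $2g-2$. By \eqref{eq:identity}, an example with $b_1=2g-2$ would need $(g+1)/2\leq d\leq5$.\\
(3) We have not tried to make $c_0$ small, and we do not know whether $B_P(g)=B(g)$ for large $g$.
\end{remark}

\end{document}
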